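# Ivrii's conjecture and Weyl's two-term law in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periodic billiard trajectories have measure zero in every planar domain with piecewise $C^\infty$ boundary. Consequently, Weyl's two-term asymptotic formula holds for every smooth bounded planar domain. In dimension $n\ge3$ we prove both statements for all but countably many affine shapes of any smooth domain.

## 1. Introduction

Let $N(\lambda)$ count the Dirichlet or Neumann eigenvalues $\le\lambda^2$ of a smooth bounded domain $\Omega\subset\mathbb R^n$. Weyl conjectured in 1913 that $N(\lambda)$ is the sum of a volume term, a boundary term and a remainder $o(\lambda^{n-1})$. Ivrii [Iv] proved this under the assumption that the periodic billiard trajectories have measure zero, and conjectured that the assumption always holds. Eswarathasan, Polterovich and Toth [EPT] proved lower bounds for the remainder. Even for some of their examples, such as non-analytic domains of constant width, the upper bound was not available.

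Ivrii's conjecture was known in the following cases:

- orbits of period three [Ry, St, Vo, Wo], and of period four in the plane [GK];
- convex analytic domains, and polygonal and piecewise concave ones (Vassiliev [Va]; see [SV]);
- Baire-generic smooth domains [PS] and very general algebraic planar tables [We];
- odd periods, for algebraic planar mirrors avoiding the circular points [G1].

The recent survey [Kr] lists Weyl's conjecture as open. We prove both conjectures in the plane.

**Theorem 1.** *Suppose that a ray is reflected transversally by finitely many (at least one) germs of $C^\infty$ plane curves, and leaves along the oriented line on which it arrived. Then the composition of these reflections, acting on nearby oriented lines, is not tangent to the identity to infinite order.*

**Theorem 2.** *In every bounded planar domain with piecewise $C^\infty$ boundary, the periodic billiard trajectories have measure zero. If the boundary is $C^\infty$, then*
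$$N(\lambda)=\frac{|\Omega|}{4\pi}\lambda^2\mp\frac{|\partial\Omega|}{4\pi}\lambda+o(\lambda),$$
*with the minus sign for Dirichlet and the plus sign for Neumann conditions.*

As usual, the null set of trajectories that meet corners or tangencies is discarded.

Theorem 1 proves the planar case of the Safarov–Vassiliev conjecture that there are no absolutely periodic orbits [SV]. It also shows that the rays which leave a system of smooth mirrors undeviated after reflections form a null set (Plakhov's invisibility problem; see [G2] for four reflections). Both theorems are sharp in natural senses. Tangency to the identity of any finite order does occur [Ca], and no bound $O(\lambda^{1-\delta})$ on the remainder holds for all smooth convex domains [LT].

In higher dimensions we do not obtain the full conjecture, but we prove the following.

**Theorem 3.** *Let $\Omega\subset\mathbb R^n$, $n\ge3$, be any bounded $C^\infty$ domain. For all but countably many constant Euclidean metrics $g$ with $\det g=1$, the periodic trajectories of $(\Omega,g)$ have measure zero, and hence Weyl's conjecture holds.*

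**Method.** We regard the Taylor series of the successive reflection points as elements of a differential field. After removing flat mirrors, backtracking and the commutation of confocal conics, we show that the successive reflections generate independent field extensions. The outgoing line therefore cannot equal the incoming one.

The passage to Taylor series at a density point is standard [SV]. The idea of complexifying and studying tangent and isotropic rays comes from [GK, G1, G2]. Apart from Ivrii's theorem, the one deep input is the solution of the polynomial Birkhoff conjecture by Bialy–Mironov and Glutsyuk, stated in §3.1.

## 2. Formal chains of reflections

### 2.1. Lines and vertices

Let $\mathbb K$ be an algebraic closure of the fraction field of $\mathbb C[[z_1,z_2]]$. Let $\mathcal D$ be the $\mathbb K$-span of the two partial derivatives, and $d$ the differential along $\mathcal D$.

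A *line* $\ell$ is $y=ax+b$ with $a,b\in\mathbb K$ and $da\wedge db\ne0$. It determines a basis $\partial_a,\partial_b$ of $\mathcal D$ and a field $X(\ell)=\mathbb C(a,b)$, which is a copy of the function field of the dual projective plane.

A field $F\supset X(\ell)$ is *stable* if it is closed under $\partial_a,\partial_b$. This does not depend on the choice of a line defined over $F$. Algebraic extensions of stable fields are stable, and so are composita of stable fields with a line in common.

A *vertex* on $\ell$ is a point $p=(x,y)\in\ell$ with $dx\wedge dy=0$ that is of one of two kinds:

- *transcendental*: $x,y$ are algebraically independent over $\mathbb C$;
- *algebraic*: $p$ is a generic point of an irreducible algebraic curve $\Gamma$ containing a real arc. We call $\Gamma$ the *mirror* of $p$, and call $p$ *flat* if $\Gamma$ is straight.

For a non-flat vertex put $y'=dy/dx$, and so on, and
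$$K_p=\mathbb C(x,y,y',y'',\dots),\qquad Y_p=K_p(a),\qquad V_p=\partial_a-x\partial_b,\qquad \varepsilon=y'-a .$$
Since $\varepsilon\,dx=x\,da+db$, we have
$$V_pK_p=0,\qquad V_pa=1,\qquad \varepsilon\partial_b|_{K_p}=d/dx. \tag{2.1}$$
Thus $Y_p$ is stable and $a$ is transcendental over $K_p$.

Let $R_p$ be the Euclidean reflection in the tangent at $p$. Let $u$ be a unit vector along $\ell$ and $q$ any point of $\ell$. The form $\omega=d(u\cdot dq)$ does not depend on $q$ and is a nonzero multiple of $da\wedge db$. Taking $q=p$ shows that reflection preserves $\omega$. So $R_p\ell$ is again a line, and it gives the same field $Y_p$.

A *chain* is a sequence $\ell_0,p_1,\ell_1,\dots,p_k,\ell_k$ with $\ell_j=R_{p_j}\ell_{j-1}$. Its *transport* is the isometry $R_{p_k}\cdots R_{p_1}:\ell_0\to\ell_k$.

### 2.2. Discriminants

Write $f\equiv g$ in a field if $f/g$ is a square there.

A *family* is an irreducible curve in the dual plane other than the two pencils $a=\pm i$ of isotropic lines. The *support* $\operatorname{supp}f$ of a nonzero rational function on the dual plane is the set of families along which $f$ has odd order.

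For a mirror $\Gamma$ of degree $d\ge2$, the points of $\Gamma\cap\ell$ have Galois group $S_d$ over $X(\ell)$ [ACGH, III.1]. Let $D_\Gamma$ be their discriminant. Its support consists of the dual curve $\Gamma^*$ and the non-isotropic pencils through those points where $\sum(\text{multiplicity}-1)$, summed over the branches, is odd. Over a field containing some of the $d$ points, the discriminant of the remaining ones is $\equiv D_\Gamma$.

### 2.3. Conics and reduced words

For a conic $C$, take $D_C(a,b)$ to be the quadratic equation of $C^*$. Put $E=1+a^2$ and $J=D_C/E$. The conics confocal with $C$ are those whose duals are level curves of $J$.

Reflection at $p\in C$ preserves $J$ and multiplies $E$ by a square in $Y_p$. Hence a chain with vertices on distinct confocal conics $C_1,\dots,C_s$ generates the field
$$X(\ell)\big(\sqrt{D_{C_1}(\ell)},\dots,\sqrt{D_{C_s}(\ell)}\big), \tag{2.2}$$
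where $\ell$ is any one of its lines.

A *block* is a maximal string of consecutive vertices on confocal conics. A chain is *reduced* if it has no flat vertices, consecutive vertices are distinct, and within each block the vertices on any one conic are consecutive. The latter form a *run*.

**Lemma 2.1.** *A chain without flat vertices can be replaced by a reduced chain, possibly empty, with the same end lines and the same transport.*

*Proof.* Two equal consecutive vertices cancel. By the classical double reflection theorem [DR, Theorem 2.11], reflections in two confocal conics $C,C'$ can be replaced by reflections in $C',C$ with the same end lines. These two moves lead to a reduced chain.

It remains to show that the closed chain of four reflections arising in the second move has trivial transport. The transport preserves the orientation of the line, because reflections preserve $\omega$. So it is a translation by the signed perimeter $L$. The reflection law gives $dL=0$. The vector $L(1,a)/\sqrt E$ is defined over the field (2.2), in which $E$ is not a square. Hence $L=0$. ∎

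The *letters* of a reduced chain are its blocks and its remaining single vertices. Blocks count as algebraic letters. We write the chain as a *word* $M_1\cdots M_m$, and renumber the lines so that $M_i$ leads from $\ell_{i-1}$ to $\ell_i$. If $M_i$ is a single vertex, we also call it $p_i$.

Put $X_i=X(\ell_i)$. Let $Y_i$ be the field of $M_i$, that is, $Y_{p_i}$ or (2.2), and set
$$F_{i,j}=Y_i\cdots Y_j,\qquad F_{i,i-1}=X_{i-1}.$$
The *discriminants* of an algebraic letter are $D_\Gamma$ for a single vertex, and the nonempty products of distinct $D_{C_i}$ for a block. Subwords and reversals of reduced words are reduced.

## 3. Three lemmas

### 3.1. No finite invariant set of families

We use the following theorem. It is the main algebro-geometric theorem of [G3, §1.2], which builds on [BM], stated here in dual form.

**Theorem (Bialy–Mironov, Glutsyuk).** *Let $\Gamma$ be an irreducible algebraic curve that is not a line. Let $I$ be a nonconstant rational function on the dual plane with poles only on the isotropic pencils. If $I(R_P\lambda)=I(\lambda)$ for generic $P\in\Gamma$ and all $\lambda\ni P$, then $\Gamma$ is a conic.*

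Fix a mirror $\Gamma$ of degree at least 3, and let $\lambda$ be the generic member of a family $\Delta$. A *flag* over $\Delta$ is a pair $(P,\lambda)$, where $P$ is a simple, nonconstant intersection point of $\lambda$ with $\Gamma$. Then $(P,R_P\lambda)$ is a flag over some family, which we call a *neighbour* of $\Delta$. This relation is symmetric, and each family has finitely many neighbours.

Let $P_1,\dots,P_d$ be the points of $\Gamma\cap\ell$, and put $f_i=f(R_{P_i}\ell)$. By Hensel's lemma, $s$ distinct flags over $\Delta$ define a place of $X(\ell)(P_1,\dots,P_s)$ unramified over $\Delta$. The reflected flags are unramified too. Therefore:

> (3.1) At this place, $f_i$ has odd order exactly when the $i$-th flag reflects into $\operatorname{supp}f$.

**Lemma 3.1.** *Let $p\in\ell$ be transcendental, or have a mirror of degree at least 3.*

(a) *There is no nonempty finite set of families whose members through $p$ form an $R_p$-invariant set. In the algebraic case this says that no nonempty finite set of families is closed under taking neighbours.*

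(b) *If $f(\ell)\equiv g(R_p\ell)$ in $Y_p$, then $f$ and $g$ have empty support.*

(c) *In the algebraic case, if $f_1f_2\equiv1$ in $X(\ell)(P_1,P_2)$, then $f$ has empty support.*

*Proof.* (a) Let $\Psi$ be the reduced homogeneous equation of the union, of degree $h$. On the pencil through $p$ its zeros are simple, except possibly at the tangent, which $R_p$ fixes. So $\Psi\circ R_p=\pm\Psi$ on this pencil, and $I=\Psi^2/E^h$ is invariant. In the algebraic case this contradicts the theorem above.

In the transcendental case we follow Bolotin [Bo]. The derivative of $I$ along the pencil vanishes at the tangent. This says that $I(y',y-xy')$ is constant. So the tangents lie on an algebraic curve, and so does their envelope $p$, a contradiction.

(b) Compare orders on the pencil through $p$. Apart from the tangent, the involution $R_p$ exchanges the members of $\operatorname{supp}f$ and of $\operatorname{supp}g$. Apply (a) to the union.

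(c) By (3.1), over each family either all flags or none reflect into $\operatorname{supp}f$. So $\operatorname{supp}f$ together with its neighbours is closed under taking neighbours. ∎

### 3.2. Growth under reflection in a conic

**Lemma 3.2.** *Let a run of $n\ge1$ vertices on a conic $C$ lead from $\ell$ to $\ell'$. Suppose that $\operatorname{supp}f$ contains a family $\Delta$ of degree $\ge2$ on which $J$ is nonconstant. Then the norm $Nf\in X(\ell')$ of $f(\ell)$ has a family of degree $\ge3$ in its support. In particular, $\ell'$ is not defined over $X(\ell)$.*

*Proof.* The field of the run is $\mathbb C(C\times C)$. Let $\pi$ be the double cover that sends a pair of points to its chord, and let $\beta(P_0,P_1)=(P_1,P_2)$ be the billiard map. Then
$$Nf\circ\pi=(f\circ\pi\beta^{-n})(f\circ\pi\beta^{n}).$$
Choose a curve $Z$ over $\Delta$, and let $d_k$ be the degree of the $k$-th point $P_k:Z\to C$ of the orbit.

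*Claim: the sequence $(d_k)_{k\in\mathbb Z}$ is convex and unbounded, and $d_{-1},d_0,d_1,d_2$ are not all equal to 1.*

For a noncircular ellipse or a hyperbola, $P_{k\pm1}$ are the roots of a binary quadratic whose coefficients have bidegree $(2,1)$ in $(P_k,J)$. These coefficients have no common zero, since $C$ contains no focus and no circular point. Thus
$$d_{k-1}+d_{k+1}=2d_k+\deg J|_Z.$$

For a circle, $P_k=P_0\rho^k$ in the complex coordinate, with $\rho$ nonconstant on $Z$. So $d_k=\frac12\sum_v|v(P_0)+kv(\rho)|$ is convex, and $d_k+d_{k+j}\ge j$.

For the parabola $y=x^2/2$, the abscissae satisfy
$$s_{k+1}+s_{k-1}=\mu s_k,\qquad s_{k+1}s_{k-1}=s_k^2+2-\mu,$$
where $\mu$ is a Möbius function of $J$. No $s_k$ is identically infinite on $Z$, since then all would be. Let $\delta_k\ge0$ be the pole order of $s_k$ at a point of $Z$. Then $\delta_{k-1}+\delta_{k+1}$ is the larger pole order of the two right-hand sides, which is at least $2\delta_k$. At a pole of $\mu$ we also have $\max(\delta_{k-1},\delta_{k+1})>\delta_k$, so $(\delta_k)$ is unbounded there. If four consecutive $d_k$ were 1, each $(\delta_k)$ would be affine with values in $\{0,1\}$ on that range, hence constant. This fails at a pole of $\mu$. The claim follows.

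The pullback of a line under $\pi\beta^k|_Z$ has degree $H_k=d_k+d_{k+1}$, and $H_0\ge2$. By the claim, $\max(H_{-1},H_0,H_1)\ge3$.

The $\beta^kZ$ are distinct places of $\mathbb C(C\times C)$ over $\mathbb C(J)$. So the set $S$ of those $k$ for which $f\circ\pi$ has odd order at $\beta^kZ$ is finite. It contains $0$, since $\pi$ ramifies only over $J=0$. Hence $Nf\circ\pi$ has odd order at $\beta^kZ$ for $k=\min S-n$ and for $k=\max S+n$.

By convexity, the maximum of $H$ between these two indices is attained at one of them, and it is at least 3. We can choose this index so that $\pi$ is birational on $\beta^kZ$. Indeed, otherwise $H$ is symmetric about $k$. It is then minimal at $k$, hence constant on the interval, and we use the other index. Two symmetries would make $H$ periodic. Now $\pi(\beta^kZ)$ is the required family.

Finally, if $\ell'$ were defined over $X(\ell)$, then $X(\ell')=X(\ell)$ and $Nf=f^2$. ∎

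### 3.3. Independence of a transcendental vertex

We use a standard fact [Ko, II.1]. A subfield $T$ closed under a derivation $V$ is linearly disjoint from $\ker V$ over $T\cap\ker V$. For a field $K\subset\ker V$, the kernel of $V$ in $TK$ is $(T\cap\ker V)K$. In particular:

> (3.2) If $V_p$ and $V_{p'}$ are not proportional, then $K_p$ and $K_{p'}$ are linearly disjoint over $\mathbb C$.

The next lemma is in the spirit of the classical converse to Abel's theorem.

**Lemma 3.3.** *Let $F\supset X(\ell)$ be stable, and let $p=(x,y)\in\ell$ be a vertex with $x$ transcendental over $F$. Put $V=V_p$.*

(a) *The kernel of $V$ in $F(x)$ is $\mathbb C(x,y)$.*

(b) *$Y_p$ and $F^{\rm alg}$ are linearly disjoint over $X(\ell)$. In particular, $FY_p/F$ is regular.*

(c) *If $0\ne h\in FY_p$ and $Vh=(\alpha-x\beta)h$, with $\alpha,\beta\in F$ and $\partial_b\alpha=\partial_a\beta$, then $h=ke$ with $k\in K_p$ and $e\in F$.*

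*Proof.* We prove (a) for any differential field $F\supset\mathbb C(a,b)$, with $\mathbb C$ replaced by its field of constants $\mathcal C$.

Regard $x$ as an indeterminate, with $\partial_a,\partial_b$ acting on coefficients, and let $T=\ker V$. The derivations $D_x=\partial/\partial x-a\partial_b$ and $D_y=\partial_b$ commute with each other and with $V$.

If $r\in T$, then for some $N$ the Wronskian of $x^i,x^ir$ ($0\le i\le N$) with respect to $\partial/\partial x=D_x+aD_y$ vanishes. It is a polynomial in $a$ over $T$, and $a$ is transcendental over $T$. So it also vanishes for $D_1=D_x$ and for $D_2=D_x+D_y$. With $x_1=x-y$, $x_2=y$ and $T_i=T\cap\ker D_i$, this gives
$$T=T_1(x_1)=T_2(x_2).$$
Write an element of $T_1$ as a reduced fraction over $T_2[x_2]$ with monic denominator. Applying $D_1$ shows that its coefficients lie in $T_1\cap T_2=\mathcal C$. Thus $T_1=\mathcal C(x_2)$, and (a) follows.

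(b) By (a), $K_p$ and $F^{\rm alg}(x)$ are linearly disjoint over $\mathbb C(x,y)$. So $Y_p$ and $F^{\rm alg}(x)$ are linearly disjoint over $X(\ell)(x)$, which implies (b).

(c) Adjoin an indeterminate $u$ with $\partial_au=-\alpha u$ and $\partial_bu=-\beta u$. Let $\mathcal C$ be the field of constants of $F(u)$. By (a), $hu\in\mathcal CK_p$.

Expand in powers of $u$. Each term of an element of $\mathcal C$ is itself a constant. So it is a complex multiple of $e_ju^j$, where $e_j\in F$ depends only on $j$. Hence the coefficient of $u$ in any element of $\mathcal CK_p$ lies in $K_pe_1$. ∎

## 4. The freeness theorem and the proof of Theorems 1 and 2

Call a reduced word *free* if every subword $AM_1\cdots M_mB$ with $m\ge0$, read in either direction, satisfies the following two conditions with $F=F_{1,m}$.

**(F1)** If $B$ is transcendental, then its abscissa $x_B$ is transcendental over $Y_AF$.

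**(F2)** Suppose that $A$ and $B$ are algebraic, and are not adjacent vertices on one mirror. Then $f(\ell_0)\not\equiv g(\ell_m)$ in $F$ for all discriminants $f$ of $A$ and $g$ of $B$.

**Theorem 4.1.** *Every reduced word is free.*

We first record what freeness means for the tower of fields.

**Lemma 4.2.** *In a free word, each step $F_{i,j}/F_{i,j-1}$ has one of the following types.*

- *If $M_j$ is transcendental, the step is regular.*
- *If $M_j$ is a block of $s$ conics, the step is Galois with group $(\mathbb Z/2)^s$.*
- *If $M_j$ has a mirror of degree $d\ge3$, the step adjoins one of $e$ conjugate points with Galois group $S_e$. Here $e=d-1$ if $j>i$ and $M_{j-1}$ has the same mirror, and $e=d$ otherwise.*

*In the situation of (F2), the Galois closures of $Y_AF$ and $FY_B$ over $F$ are linearly disjoint. Finally, the last line of a nonempty free word is not defined over $X_0$.*

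*Proof.* Use induction on the length. Transcendental steps are regular by Lemma 3.3, and regular extensions do not change Galois groups.

Every nontrivial quotient of $S_e$ or of $(\mathbb Z/2)^s$ has a quotient of order 2. So if the two Galois closures were not disjoint, they would share a quadratic subfield. Their quadratic subfields are given by the discriminants, so this is excluded by (F2). The case of adjacent vertices on one mirror is immediate. This proves the first two assertions.

If the last letter is a single vertex, that vertex is $\ell_{m-1}\cap\ell_m$. So $\ell_m$ is not defined over $F_{1,m-1}$. If the last letter is a block, then by Lemma 3.2 the line $\ell_m$ generates the last quadratic extension of the block, and the same conclusion holds. ∎

We shall often use the following consequence. It remains true after any base extension that preserves the type of the step.

> (4.1) If a nonsquare becomes a square in one step, then the letter is a block or has $e=2$ (a repeated cubic), and the nonsquare is congruent to one of its discriminants.

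Indeed, regular steps and steps with $e\ge3$ have no quadratic subextension.

*Proof of Theorem 1.* Suppose the composition is tangent to the identity to infinite order. Taylor series in coordinates $z_1,z_2$ on the space of incoming lines give a chain with $\ell_k=\ell_0$. Its transport is the translation $\tau$ by $-Lu_0$, where
$$L=\sum_{j<k}|p_{j+1}-p_j|-(p_k-p_1)\cdot u_0.$$
By the triangle inequality, $L(0)>0$.

Remove each flat vertex by reflecting the rest of the chain in its mirror, and then apply Lemma 2.1. We obtain a reduced chain from $\ell_0$ to $\rho\ell_0$ with transport $\rho\tau$, where $\rho$ is a constant isometry. By Theorem 4.1 and Lemma 4.2 this chain is empty. So $\rho$ fixes the generic line and is the identity. Then $\tau$ is the identity too, contradicting $L\ne0$. ∎

*Proof of Theorem 2.* If the periodic trajectories had positive measure, some smooth composition of transversal reflections would have a fixed set of positive measure. At a density point of this set it would be tangent to the identity to infinite order, contrary to Theorem 1. The spectral statement then follows from [Iv]. ∎

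We prove Theorem 4.1 by induction on the number of letters. So consider a reduced word $AM_1\cdots M_mB$ all of whose proper subwords are free. We prove (F2) in §5 and (F1) in §6.

## 5. Algebraic mirrors

For $m=0$, (F2) holds because the two supports contain different dual curves. For $m\ge1$ it is contained in the next proposition.

**Proposition 5.1.** *Let $AM_1\cdots M_m$ be free, with $m\ge1$, and let $f$ be a discriminant of $A$. Suppose that either*

- *$g\in X_m$, or*
- *$m\ge2$, the letter $M_m$ is a block or lies on a cubic, and $g\in Y_m$.*

*Then $f(\ell_0)\not\equiv g$ in $F_{1,m}$.*

*Proof.* We use induction on $m$, over all words. Assume that $f(\ell_0)\equiv g$. Put $G=F_{2,m}$, so that $g\in G$. We distinguish cases according to $M_1$.

### Case 1: $M_1$ is transcendental

The field $Y_1(\sqrt{f(\ell_0)})$ is algebraically independent from $G$ over $X_1$, and it lies in $Y_1G^{\rm alg}$. If it is regular over $X_1$, it is linearly disjoint from $G^{\rm alg}$, and so equals $Y_1$. Otherwise it contains a quadratic extension of $X_1$. Either way, $f(\ell_0)$ is congruent in $Y_1$ to an element of $X_1$. This contradicts Lemma 3.1(b).

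### Case 2: $M_1$ is a block

Let its runs have end lines $\ell_0=\lambda_0,\lambda_1,\dots,\lambda_s=\ell_1$. Let $\sigma$ be the involution of $Y_1/X_1$ that fixes the runs $2,\dots,s$. Put $h=f(\ell_0)\,\sigma f(\ell_0)$, which is the norm of $f(\ell_0)$ to $X(\lambda_1)$.

Since $A$ is not confocal with $M_1$, Lemma 3.2 and (2.2) show that $h$ is not a square in $Y_1$. But $\sigma$ extends to $F_{1,m}/G$, so $h$ is a square in $F_{1,m}$. By (4.1), for some $j\ge2$ and some discriminant $q$ of $M_j$,
$$h\equiv q(\ell_{j-1})\quad\text{in }F_{1,j-1}.$$
If $j\ge3$, this contradicts the induction hypothesis for the reversed word $M_jM_{j-1}\cdots M_1$. So $j=2$, and $M_2$ is a block.

If $s=1$, the support of $h$ now consists of conics, contrary to Lemma 3.2. If $s\ge2$, the involution $\sigma'$ of $Y_1$ that fixes the runs $1,\dots,s-1$ fixes $h$. So $q(\ell_1)\,\sigma'q(\ell_1)$ is a square in $Y_1$. This contradicts Lemma 3.2 for the last run, read backwards.

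### Case 3: $M_1$ has a mirror $\Gamma$ of degree $d\ge3$, and $e=[F_{1,m}:G]\ge3$

Let $P_1=p_1,P_2,\dots,P_d$ be the points of $\Gamma\cap\ell_1$, with $P_d=p_2$ if $M_2$ lies on $\Gamma$. Put $f_i=f(R_{P_i}\ell_1)$ and $L=X_1(P_1,\dots,P_d)$. Let $G_0=X_1$ if $e=d$, and $G_0=Y_2$ otherwise.

Conjugation over $G$ gives $f_2\equiv g$, so $f_1f_2$ is a square in $G(P_1,P_2)$. We claim that it is a square in $L$.

By Lemma 4.2, the steps from $G_0$ to $G$ keep their types after adjoining $L$. If the claim failed, (4.1) would give $f_1f_2\equiv q\not\equiv1$ in $LG'$, where $G'$ is a stage of this tower and $q\in G'$. Conjugation by $S_e$ gives $f_1f_3\equiv f_2f_3\equiv q$. Multiplying the three congruences gives $q\equiv1$, a contradiction.

Thus $f_1f_2$ is a square in $L\cap G(P_1,P_2)=G_0(P_1,P_2)$. By Lemma 3.1(c), it is not a square in $X_1(P_1,P_2)$. The extension between these two fields has a quadratic subextension only when $d=4$ and $e=3$. So $\Gamma$ is a quartic, $M_2$ lies on $\Gamma$, and
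$$f_1f_2\equiv D\quad\text{in }X_1(P_1,P_2),\qquad D=D_\Gamma. \tag{5.1}$$
So far we have used only that $\operatorname{supp}f\ne\emptyset$ and $g\in G$.

By symmetry, $f(\ell_0)f(\ell_2)\equiv D(\ell_1)$ in $Y_1Y_2$. So $D(\ell_1)$ is congruent to $gf(\ell_2)\in F_{3,m}$. This holds in $F_{1,m}$, and hence in $G$, since $e$ is odd. We may therefore repeat the argument with $D$ and the word $M_2\cdots M_m$. It shows that (5.1) holds with $f=D$. We now exclude this.

By (3.1), of any two flags over a family in $\operatorname{supp}D$, exactly one reflects into $\operatorname{supp}D$. The flags over a pencil are all conjugate. So a pencil in $\operatorname{supp}D$ has only one flag. Its centre is then a triple point $O$, with two branches of multiplicities 1 and 2.

The tangent $\lambda_t$ at a generic point $t$ of the normalization $\tilde\Gamma$ carries two flags. The one that reflects into $\operatorname{supp}D$ has the form $(\phi(t),\lambda_t)$, where $\phi$ is a nonconstant self-map of $\tilde\Gamma$. Let $\zeta=(1+ia)/(1-ia)$ be the direction of a line, and write $\zeta(t)=\zeta(\lambda_t)$. The reflection law reads
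$$\zeta(t)\,\zeta(R_{\phi(t)}\lambda_t)=\zeta(\phi(t))^2. \tag{5.2}$$

Suppose first that the reflected line passes through $O$. Then $\phi(t)$ determines $\lambda_t$, so $\deg\phi=1$. The second factor in (5.2) has degree at most 1, so $\deg\zeta\le1$ on $\tilde\Gamma$. But a quartic with such a triple point has class 5, and the line at infinity has multiplicity at most 3 on its dual. So $\deg\zeta\ge2$, a contradiction.

Hence the reflected line is a tangent $\lambda_{\iota(t)}$. Its flag at $\phi(t)$ reflects back to $\lambda_t$. So $\phi\iota=\phi$ and $\iota^2=\mathrm{id}$. Comparing degrees in (5.2) gives $\deg\phi=1$, and so $\iota=\mathrm{id}$. Thus $\lambda_t$ is the normal at $\phi(t)$.

Write oriented tangents as $x\cos\theta+y\sin\theta=h(\theta)$. The map from tangent to normal is $(\theta,h)\mapsto(\theta+\pi/2,h')$, and it is now a birational automorphism of the curve of oriented tangents. Its fourth power preserves $e^{i\theta}$, so it has finite order $N$. Hence $h^{(N)}=h$. Since $h$ is algebraic in $e^{i\theta}$, it is a combination of $e^{\pm i\theta}$. Then all tangents pass through one point, which is absurd.

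### Case 4: $M_1$ and $M_2$ lie on the same cubic $\Gamma$

Keep the notation $P_1=p_1$, $P_3=p_2$, and put $n=f_1f_2f_3\in X_1$. The element
$$f_1f_2\equiv n\,f(\ell_2)$$
of $Y_2$ is the norm of $f_1$ to $G$, so it is a square in $G$. By Lemma 3.1(b), it is not a square in $Y_2$.

By (4.1), it is congruent in $F_{2,j-1}$ to a discriminant $q$ of some $M_j$ with $j\ge3$. The induction hypothesis for $M_j\cdots M_2$ excludes $j\ge4$. So $f_1f_2\equiv q(\ell_2)$ in $Y_2$, and Lemma 3.1(b) gives
$$\operatorname{supp}n=\emptyset,\qquad \operatorname{supp}f=\operatorname{supp}q. \tag{5.3}$$
Here $M_3$ either lies on $\Gamma$ or is a block.

**(i) $M_3$ lies on $\Gamma$.** Every irreducible cubic has a smooth flex $o$. Near $o$, choose projective coordinates in which $\Gamma$ is $P(s)=(s,s^3+O(s^4))$. On the pencil through $P(s)$ use the coordinate $\xi=\text{slope}/s^2$, and take limits as $s\to0$. Then:

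- A line with finite $\xi$ meets $\Gamma$ again at points $P(s')$ with $s'/s\to z$, where $z^2+z+1=\xi$.
- The tangent at $P(s)$ has $\xi=3$. One other tangent through $P(s)$ has $\xi=3/4$, and any further ones have $\xi=\infty$.
- The line to a fixed point has $\xi=1$, $0$ or $\infty$, according as that point is $o$, lies elsewhere on the flex tangent, or lies off it.

So the lines through $P(s)$ that belong to $\operatorname{supp}f=\operatorname{supp}D_\Gamma$ have $\xi\in\{3,3/4,\infty\}$.

Reflection fixes the tangent and exchanges the lines to the two circular points. In the coordinate $\eta=1/(\xi-3)$ it therefore tends to $\eta\mapsto c-\eta$, where
$$c\in\{0,-\tfrac13,-\tfrac12,-\tfrac23,-\tfrac56,-1\}.$$
Reflect the tangent with $\xi=3/4$. The resulting line $\lambda(s)$ has coordinate $\xi_0=3+9/(9c+4)\ne0$, and, respectively,
$$(4\xi_0-3)/9\in\{2,\,5,\,-7,\,-1,\,-\tfrac17,\,\tfrac15\}.$$
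None of these is a rational square. So both roots $z$ lie outside $\mathbb Q$, and so does $z^2=\xi_0-1-z$.

At each of its other two intersection points, $\lambda(s)$ has coordinate $\xi_0/z^2\notin\mathbb Q$. It therefore does not reflect into $\operatorname{supp}f$ there. Thus exactly one of its three flags reflects into $\operatorname{supp}f$. By (3.1), its family lies in $\operatorname{supp}n$, contradicting (5.3).

**(ii) $M_3$ is a block.** Then $g\in F_{3,m}$. Put $X'=X_2(\sqrt{q(\ell_2)})\subset Y_3$. We first show that
$$f_1\equiv g'\quad\text{in }Y_1Y_2X',\quad\text{for some }g'\in X'. \tag{5.4}$$

Choose the sign so that $h=f_1+f_2\pm2\sqrt{f_1f_2}\in Y_2X'$ is nonzero. Then $f_1h=(f_1\pm\sqrt{f_1f_2})^2$. We have $F_{1,m}=G(\sqrt{D_\Gamma(\ell_1)})$. So, after multiplying $h$ by $D_\Gamma(\ell_1)$ if necessary, $h\equiv g$ in $G$.

Let $g'\in X'$ be the norm of $h$ for the cubic extension $G/F_{3,m}$. Then $g'\equiv g$, so $hg'$ is a square in $G$. Its norm is $g'^4$. Suppose it were not already a square in $Y_2X'$. Then at some stage $T$ of the tower $X'\subset Y_3\subset F_{3,4}\subset\cdots$ it would be congruent in $Y_2T$ to a nonsquare $t$ of $T$. Taking norms gives $t^3\equiv1$ in $T$, which is impossible. This proves (5.4).

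Call $\Gamma^*$ and the pencils *leaves*. A leaf has just one neighbour, and every other family has three flags. Let $\mathcal S_0=\operatorname{supp}f$. Let $\mathcal S_1$ be the set of its neighbours, and $\mathcal S_2$ the set of neighbours of $\mathcal S_1$ outside $\mathcal S_0$.

Let $\mu$ be the generic member of a family in $\mathcal S_2$, and fix a place of $X'$ over this family. It is unramified, by (5.3). Choose a flag $(Q,\mu)$ such that $\lambda=R_Q\mu$ does not belong to a leaf, and then a flag $(P,\lambda)$ with $P\ne Q$. These choices give a place of $Y_1Y_2$ unramified over $X_2$.

By linear disjointness, the two places have a common extension to $Y_1Y_2X'$. By (5.4), whether $R_P\lambda$ belongs to $\mathcal S_0$ depends only on the order of $g'$ at the fixed place. By the definition of $\mathcal S_2$, it does belong for one choice of $Q,P$. Hence it does for all choices.

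So every neighbour of $\mathcal S_2$ is in $\mathcal S_1$ or is a leaf. Adding these leaves to $\mathcal S_0\cup\mathcal S_1\cup\mathcal S_2$ gives a finite set closed under taking neighbours. This contradicts Lemma 3.1(a), and the proposition is proved. ∎

## 6. Transcendental mirrors

Suppose that (F1) fails, so $x_B$ is algebraic over $FY_A$, where $F=F_{1,m}$. In this section "independent" means algebraically independent.

Since $x_B$ is transcendental over $F$, the letter $A$ is transcendental. By Lemma 3.3(b), $x_A$ must be algebraic over $FY_B$. By stability,
$$W=FY_AY_B\quad\text{is algebraic over both }FY_A\text{ and }FY_B.$$
In Steps 1–3, write $A=(x,y)$ and $\ell_0=(a,b)$.

**Step 1. $K_A$ and $K_B$ are independent over $\mathbb C$.**

By (3.2), it suffices to show that $V_A$ and $V_B$ are not proportional. Suppose they are, and write $\ell_m=(a_m,b_m)$. Then $x_B=-V_Ab_m/V_Aa_m$ and $y_B=a_mx_B+b_m$ lie in $F(x)\cap\ker V_A$. By Lemma 3.3(a), they lie in $X_0(x)$.

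Linear disjointness of $X_0(x)$ and $F$ now gives $a_m,b_m\in X_0$. By Lemma 4.2, $m=0$. Then $A=B$, which is impossible in a reduced word.

**Step 2. $K_A$ has finite transcendence degree.**

Let $T_s=F(x,y,y',\dots,y^{(s)})^{\rm alg}$ and $T_{-1}=F^{\rm alg}$. Choose $s\ge0$ minimal with $x_B\in T_s$. Then $T_s$ is algebraic over $T_{s-1}(x_B)$.

The derivation $V_B$ maps $T_{s-1}$ into $T_s$ and kills $x_B$, so it preserves $T_s$. Hence $y^{(s+1)}=V_By^{(s)}/V_Bx\in T_s$, as required.

So $K_A$ and $K_B$ are finitely generated, of the same transcendence degree $r+1$, where $r=\operatorname{trdeg}(W/F)\ge1$. Some $M_i$ is transcendental. Otherwise $\operatorname{trdeg}W=r+2<2r+2$, contrary to Step 1.

**Tangency valuations.** We use an elementary fact in characteristic zero.

> (6.1) Let $\mathcal O$ be a discrete valuation ring containing a field $k$, and let $T/k$ be an extension such that $\mathcal O\otimes_kT$ is a domain. Its localization at a minimal prime over the uniformizer is a discrete valuation ring with the same uniformizer. In the new residue field, $T$ and the old residue field are independent over $k$.

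Indeed, the tensor product of $T$ with the residue field is reduced.

For a transcendental vertex $p\in\ell$, the ring $K_p[a]_{(\varepsilon)}$ contains $X(\ell)$, because the residues $y'$ and $y-xy'$ of $a$ and $b$ are independent. Let $T\supset X(\ell)$ be linearly disjoint from $Y_p$. Then (6.1) gives a *tangency valuation* on $TY_p$. It is trivial on $T$ and on $K_p$, and has uniformizer $\varepsilon$. If $T$ is stable, then $V_p$ and $\varepsilon\partial_b$ preserve its ring, and
$$V_p\varepsilon=-1,\qquad \varepsilon\partial_b\varepsilon=y''.$$

**Step 3. A tangency valuation of $A$ is nontrivial on $Y_B$.**

Take a tangency valuation $w$ on $FY_A$. Denote residues by bars, and let $\kappa$ be the algebraic closure of the residue field.

The derivations $\partial'=\varepsilon\partial_b/y''$ and $\partial=V_A+\partial'$ are dual to $(\varepsilon,a)$ and preserve the valuation ring. Taylor expansion along $\partial'$ embeds $FY_A$ in $\kappa((\varepsilon))$, with $\partial'=d/d\varepsilon$ and with $\partial$ acting on coefficients. Extend this embedding to $W$ using Puiseux series. This also extends $w$.

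Put $s=b-\bar b=\varepsilon^2/(2\bar y'')+\cdots$. Then $\partial_b=d/ds$, and $\partial_a$ also preserves $\kappa((s))$.

Suppose that $w$ is trivial on $Y_B$. The ring $F[Y_B]$ is closed under $\partial_b$, and all its elements have nonnegative order. So it lies in $\kappa[[s]]$. Let $\theta$ be the involution of $\kappa((\varepsilon))/\kappa((s))$. It fixes $FY_B$ and commutes with $\partial_a,\partial_b$. Hence $\theta K_A$ is algebraic over $FY_B$, and so over $FY_A$.

Both $Y_A$ and $\theta K_A$ lie in $\bar K_A((\varepsilon))$. This field is independent from $F$ over $X_0$, as one sees by taking residues in a putative relation. Thus $\theta K_A$ is algebraic over $Y_A=K_A(a)$.

However, $\theta x\ne x$, since $x=\bar x+\varepsilon/\bar y''+\cdots$. So, as in (3.2), $\theta K_A$ is independent from $K_A$. Its transcendence degree is at least 2, a contradiction.

**Step 4. The jets of the reflected tangent lines.**

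Identify $F$ with its image in $\kappa$. For every $i$, the derivation $\partial$ of $\kappa$ restricts on $F$ to the nonzero derivation $(\partial a_i)\partial_{a_i}+(\partial b_i)\partial_{b_i}$.

Choose $u\in X_i$ with $\partial u\ne0$. Let $\mathcal J_i$ be the smallest algebraically closed subfield of $\kappa$ that contains $X_i$ and is closed under $(\partial u)^{-1}\partial$. It does not depend on $u$. It is generated by the jets of the curve traced by $\ell_i$ while $\ell_0$ stays tangent to the first mirror. Two facts follow from the definition:

- $\mathcal J_0=\bar K_A^{\rm alg}$. It is independent from $F$ over $X_0$, and has transcendence degree $r-1$ over $X_0$.
- For a stable field $T\subset F$, the field $(T\mathcal J_i)^{\rm alg}$ is the same for all $i$ with $X_i\subset T$.

By Step 3 there is $0\ne t\in Y_B$ with $w(t)>0$. Take $u\in X_m$ as above. The element of $\mathcal D$ that kills $t$ and sends $u$ to 1 preserves $Y_B$. It equals
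$$\frac{\partial-c\,\partial'}{\partial u-c\,\partial'u},\qquad c=\frac{\partial t}{\partial't},\quad w(c)\ge1,$$
so it induces $(\partial u)^{-1}\partial$ on residues. Hence $\mathcal J_m$ is algebraic over the residue field of $Y_B$, which has transcendence degree at most $r+1$. Thus $\operatorname{trdeg}(\mathcal J_m/X_m)\le r-1$.

Since $\mathcal J_i\subset(\mathcal J_0F_{1,i})^{\rm alg}$, the field $\mathcal J_i$ is independent from $F_{i+1,m}$ over $X_i$. Therefore
$$\operatorname{trdeg}(\mathcal J_i/X_i)=\operatorname{trdeg}(\mathcal J_mF_{i+1,m}/F_{i+1,m})\le r-1=\operatorname{trdeg}(\mathcal J_iF/F).$$
It follows that *every $\mathcal J_i$ is independent from $F$ over $X_i$.*

**Step 5. Passing an interior transcendental vertex.**

Let $\mathbf d$ be the Kähler differential over $\mathbb C$, and $\mathcal L$ the Lie derivative. Let $u_i$ be the unit vector along $\ell_i$, and $q_i$ a point of $\ell_i$. In $\Omega_{\kappa/\mathbb C}$ put
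$$\vartheta_i=\iota_\partial\,\mathbf d(u_i\cdot\mathbf dq_i).$$
It spans the combinations of $\mathbf da_i,\mathbf db_i$ that annihilate $\partial$.

At an algebraic letter, $\vartheta_i=\vartheta_{i-1}$. At a transcendental vertex $p_i=(x,y)$, with $\ell_{i-1}=(a,b)$, Cartan's formula gives
$$\vartheta_i-\vartheta_{i-1}=\mathcal L_\partial H_i,\qquad H_i=(u_i-u_{i-1})\cdot\mathbf dp_i=\frac{\pm2\varepsilon\,(\mathbf dy-y'\mathbf dx)}{(1+y'^2)\sqrt{1+a^2}}. \tag{6.2}$$

Let $N_i$ be the $\kappa$-span of the forms of $K_{p_i}$ that annihilate $d/dx$. It contains $H_i$ and is closed under $\mathcal L_\partial$. By Step 4, the spans of the forms of $\mathcal J_i$ and of $Y_i$ meet in the span of $\mathbf da_i,\mathbf db_i$. Hence $N_i$ meets the span of the forms of $\mathcal J_i$ only in zero.

For the moment, rescale $\partial$ so that it preserves $\mathcal J_{i-1}$. This field has finite transcendence degree, so $P(\mathcal L_\partial)\vartheta_{i-1}=0$ for some monic operator $P$ with coefficients in $\mathcal J_{i-1}$. The form $P(\mathcal L_\partial)\vartheta_i$ lies in the span of the forms of $\mathcal J_i$, because $\vartheta_i$ annihilates $\partial$. So (6.2) gives
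$$P(\mathcal L_\partial)\mathcal L_\partial H_i=0. \tag{6.3}$$

Let $v$ be any tangency valuation of $p_i$ on $\mathcal J_{i-1}Y_i$. Measure orders of forms in a basis of $N_i$ defined over $K_{p_i}$. On $Y_i$ we have
$$\partial=(\partial a)V_{p_i}+\gamma\,\partial_b,\qquad \gamma=x\,\partial a+\partial b.$$
If $v(\gamma)=0$, then $\mathcal L_\partial$ lowers every nonzero order by exactly 2. Then $\mathcal L_\partial^kH_i$ has order $1-2k$, which contradicts (6.3). Hence $v(\gamma)\ge1$.

It follows that $\partial a\ne0$, and that the residue of $x$ is $-\partial b/\partial a\in\mathcal J_{i-1}$. By the independence in (6.1), this element is algebraic over $X_{i-1}$. Differentiating repeatedly shows that $\mathcal J_{i-1}$ and the residue copy of $K_{p_i}$ are both algebraic over $X_{i-1}$. Thus
$$r=1,\qquad \operatorname{trdeg}K_{p_i}=2,\qquad \kappa=F^{\rm alg}.$$

Return to the original $\partial$. Its coefficients $\partial a,\partial b$ lie in $F_{1,i-1}^{\rm alg}$. Let $v$ be a tangency valuation on $F_{1,i-1}^{\rm alg}Y_i$, and write $\gamma=\mu\varepsilon$. Applying $\varepsilon\partial_b$ to this equation gives $\partial a=\mu y''$ modulo $\varepsilon$. So $\partial$ preserves the valuation ring, and $\partial\varepsilon=\mu y''-\partial a$ is divisible by $\varepsilon$. Therefore
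$$v(\mathcal L_\partial H_i)\ge1. \tag{6.4}$$

**Step 6. The contradiction.**

For each transcendental vertex $p$ of the word, $K_p$ now has transcendence degree 2. The form $\nu_p=\mathbf dy-y'\mathbf dx$ spans the forms of $K_p$ that annihilate $\mathcal D$. So
$$\mathcal L_D\nu_p=\alpha_p(D)\nu_p\qquad(D\in\mathcal D),$$
with a closed form $\alpha_p\in K_p\,dx_p$.

By counting dimensions, $\nu_A$ and the interior forms $\nu_i$ are a basis of the forms of $W$ that annihilate $\mathcal D$. So $\nu_B$ is proportional to
$$\nu=h_A\nu_A+\sum_ih_i\nu_i.$$
By Step 1, some interior coefficient $h_i$ is nonzero. Scale $\nu$ so that the least $w$-value of its coefficients is 0. The forms $\bar\nu_A=\mathbf db_0+\bar x_A\,\mathbf da_0$ and $\nu_i$ are independent, so the reduction $\bar\nu\in\Omega_{\kappa/\mathbb C}$ is nonzero. It annihilates $\partial$.

The form $\nu$ is a combination of $\mathbf da_m,\mathbf db_m,\mathbf dt$, with $t$ as in Step 4. If $\varpi$ is a uniformizer of $W$, then $\mathbf dt$ is a multiple of a form $\mathbf d\varpi+\varpi\psi$ with $\psi$ regular. This form and $\mathbf da_m,\mathbf db_m$ are part of a basis of the regular forms, and its reduction is zero. Hence $\bar\nu$ is a combination of $\mathbf da_m,\mathbf db_m$. It is therefore proportional to
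$$\vartheta_m=\vartheta_0+\sum_i\mathcal L_\partial H_i.$$
So we may take $h_A=1$, and then $\bar h_i\nu_i=c\,\mathcal L_\partial H_i$ with $c\in X_0^{\rm alg}$. Fix $i$ with $h_i\ne0$. By (6.4), $v(\bar h_i)>0$.

The line spanned by $\nu$ is invariant under all $\mathcal L_D$. So $d\log h_i=\alpha_A-\alpha_i$. The conjugates of $h_i$ over $FY_A$ satisfy the same equation, so they are constant multiples of $h_i$. Hence $h_i^N\in FY_A$ for some $N\ge1$.

Lemma 3.3(c) gives $h_i^N=ke$ with $k\in K_A$ and $e\in F$, both nonzero. Applying $V_A$, and using that $x_A$ is transcendental over $F$, gives $d\log e=-N\alpha_i$. In particular $V_{p_i}e=0$.

On the other hand, $e=\bar h_i^N/\bar k$ with $\bar k\in X_0^{\rm alg}$, so $v(e)>0$. The derivation $V_{p_i}$ preserves the ring of $v$ and sends its uniformizer to $-1$. So $V_{p_i}e\ne0$.

This contradiction proves (F1). Theorem 4.1, and with it Theorems 1 and 2, follow. ∎

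## 7. Proof of Theorem 3

This section uses only (6.1) and the standard fact on constants in §3.3.

Consider a $g$-trajectory that starts at $(x,u)$, with $u\ne0$, and has $k$ transversal reflections. Write its position at time $s$ after the $j$-th reflection as $x_j+su_j$. The maps $(x,u)\mapsto(x_j,u_j)$ depend smoothly on $g$. They preserve $E=g(u,u)$ and the symplectic form $\sum g_{il}\,du^i\wedge dx^l$.

Put $T=g(x-x_k,u)/E$. A periodic trajectory with $k$ reflections has $T>0$ and
$$\Psi:=(u_k-u,\;x_k-x+Tu)=0.$$

**A formal family of metrics.** Suppose that uncountably many metrics are exceptional. Cover the domains of these maps, restricted to $T>0$, by countably many compact boxes. In one box, infinitely many $g$ have periodic sets of measure greater than some $\delta>0$. So some $(x^0,u^0)$ is a density point for infinitely many of them. Let $g_0$ be an accumulation point of these metrics.

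Take all $(x,u)$-derivatives of $\Psi$ at $(x^0,u^0)$. Their Taylor series at $g_0$ generate a proper ideal. This ideal contains no power of the maximal ideal, since otherwise $g_0$ would be an isolated common zero. So it vanishes on a nonconstant complex formal arc $g(t)$ with $\det g(t)=1$.

Thus $\Psi=0$ in the fraction field $\mathbb L$ of $\mathbb C[[t,x-x^0,u-u^0]]$. Symplecticity gives $dT\wedge dE=0$ at fixed $t$. Since $T$ is homogeneous of degree $-1$ in $u$,
$$0\ne T^2E\in C:=\mathbb C((t)). \tag{7.1}$$

**A valuation along the isotropic cone.** For each $j$ we construct a discrete valuation ring $\mathcal O_j\subset\mathbb L$ with the following properties:

- it has uniformizer $E$;
- it contains $C$ and the coordinates of $x_i,u_i$ for $i\le j$;
- it is closed under the partial derivatives in $(t,x,u)$.

The Jacobians are unimodular, so the last property is equivalent to closure under the partial derivatives in $(t,x_j,u_j)$. Start with $\mathcal O_0=C[x,u]_{(E)}$. We use the following observation.

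> (7.2) If a derivation $D$ preserves $\mathcal O_j$ and $DE$ is a unit, then every nonzero element of $\operatorname{Frac}\mathcal O_j$ killed by $D$ is a unit.

Given $\mathcal O_j$, work in the coordinates $(t,x_j,u_j)$. Some $\partial E/\partial u_j^i$ is a unit, since this holds for $j=0$.

The maximal ideal meets $C[u_j]$ in a prime ideal that contains $E$ and is invariant under infinitesimal rotations and dilations. It is not the ideal of the origin, so it is $(E)$. Also, $\dot g$ is not proportional to $g$, because $g(t)$ is nonconstant with constant determinant. Hence $\partial_tE=\dot g(u_j,u_j)$ is a unit.

Let $B=\ker\partial_t\subset\mathbb L$. By (7.2), $B_0=B\cap\operatorname{Frac}\mathcal O_j$ lies in $\mathcal O_j$. The fields $B$ and $\operatorname{Frac}\mathcal O_j$ are linearly disjoint over $B_0$. Let $\mathcal O_{j+1}$ be the localization of $\mathcal O_j\otimes_{B_0}B$ given by (6.1). It is closed under all the partial derivatives.

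The next hitting time $\tau$, and the differential $\nu$ of a defining function of $\partial\Omega$ at the hitting point, depend only on $(x_j,u_j)$ and not on the metric. So they lie in $B$. The nonzero element $g^{-1}(\nu,\nu)$ is killed by the derivations $\partial/\partial u_j^i-\tau\,\partial/\partial x_j^i$, which fix the hitting point. By (7.2) it is a unit. Therefore
$$u_{j+1}=u_j-\frac{2\nu(u_j)}{g^{-1}(\nu,\nu)}\,g^{-1}\nu,\qquad x_{j+1}=x_j+\tau(u_j-u_{j+1})$$
have coordinates in $\mathcal O_{j+1}$. This completes the construction.

Finally, $Tu=x-x_k$ and the coordinates of $u$ are units, so $T\in\mathcal O_k$. Then $T^2E$ is not a unit, contradicting (7.1). ∎
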